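\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Exp}{\mathsf{Exp}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Online Matching in the Plane and in Doubling Metrics:\\ The Competitive Ratio is $(\log n)^{1/2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider online metric matching, where requests arrive in adversarial order and each must be assigned on arrival to one of $n$ servers so as to minimize the total distance. In the Euclidean plane, and more generally in doubling metrics, the best known randomized competitive ratio has been $O(\log n)$ since 2012, while the best known lower bound is $\Omega(\sqrt{\log n})$. We show that the lower bound has the right exponent. We design a policy that is $O(\sqrt{\log n\log\log n})$-competitive in every normed space of fixed dimension, and $O(\sqrt{\log n}\,(\log\log n)^{5/2})$-competitive in every metric of fixed doubling dimension. The policy takes a well-separated hierarchy of clusters, gives each cluster a virtual underage cost, and lets it solve its own matching problem under randomly tilted distances. These local solutions carry requests across the boundaries of a second hierarchy, inside which a balancing rule makes the final assignments.
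\end{abstract}

\section{Introduction and Motivation}

A platform has $n$ servers at known locations and receives requests one at a time. Each request must be assigned immediately and permanently to an unused server, at a cost equal to the distance between the two. The platform would like its total cost to be close to that of the best matching in hindsight. This is the \emph{online metric matching} problem of Kalyanasundaram and Pruhs (1993) and Khuller, Mitchell and Vazirani (1994).

In applications such as ride-hailing and order fulfillment, the locations are points of the plane. Even there, deterministic policies lose a polynomial factor, so randomization is essential. Gupta and Lewi (2012) gave an $O(\log n)$-competitive randomized policy for every metric of fixed doubling dimension. Peserico and Scquizzato (2023) proved that every randomized policy has ratio $\Omega(\sqrt{\log n})$, already on the line. To the best of our knowledge, no ratio $o(\log n)$ was known in any dimension $d\ge2$. The policy of Gupta and Lewi embeds the metric in a random tree, and this step alone loses $\Theta(\log n)$.

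In this work, we close the gap up to powers of $\log\log n$. Our starting point is the solution of Foussoul and Goyal (2024) to a different problem, the distributionally robust newsvendor on a metric. They build a hierarchy of well-separated clusters and let each cluster plan on its own against a \emph{virtual underage cost}, which stands in for the price of being served from outside. Demand is then fulfilled by balancing within a hierarchy. We use these three ingredients, with each cluster solving a matching problem in place of a newsvendor problem. Our main task is to make the plans of different levels agree with each other.

\subsection{Our Main Contributions}

We give one policy, which we call \emph{Tilt-and-Balance} (TB). It takes as a parameter a random Lipschitz function, the \emph{tilt}, and our two results come from two choices of this function.

\vspace{3mm}{\noindent\bf Normed spaces.} In $\R^d$ the tilt is a random linear function.
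\begin{theorem}(informal)
In fixed dimension, the (TB) policy is $O(\sqrt{\log n\log\log n})$-competitive.
\end{theorem}

\vspace{1mm}{\noindent\bf Doubling metrics.} Without a linear structure, we build the tilt from independent bumps at all scales.
\begin{theorem}(informal)
In fixed doubling dimension, the (TB) policy is $\sqrt{\log n}\,(\log\log n)^{O(1)}$-competitive.
\end{theorem}

Together with the lower bound on the line, these theorems show that the optimal randomized ratio is $(\log n)^{1/2+o(1)}$ in $\R^d$ for every fixed $d$, and likewise for the class of metrics of doubling dimension at most a fixed $d\ge1$. We do not determine whether a $\log\log n$ factor is necessary. Our constants depend on $d$, and we obtain nothing new for general metrics.

\subsection{Related Work}

In general metrics, the optimal deterministic ratio is $2n-1$ (Kalyanasundaram and Pruhs, 1993; Khuller et al., 1994). The randomized ratio is $\Omega(\log n)$ (Meyerson, Nanavati and Poplawski, 2006) and $O(\log^2 n)$ (Bansal, Buchbinder, Gupta and Naor, 2014). Online matching on trees of bounded degree is studied by Gupta and Lewi (2012) and by Gor, Roy and Varadarajan (2026).

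On the line, Raghvendra (2018) gave a deterministic $O(\log n)$-competitive policy, and a recent preprint (arXiv:2612.47451) addresses the optimal ratio. We claim no improvement in dimension one. Deterministic policies in higher dimension are studied by Nayyar and Raghvendra (2017) and in arXiv:2612.32911. For i.i.d.\ requests, constant ratios have recently been obtained in all metrics (Fakcharoenphol, Manurangsi and Vajanopath, 2026; Fan and Kang, 2026). We make no distributional assumption.

Besides the ideas of Foussoul and Goyal (2024), we use several known tools. Our random hierarchies are those of Bartal (1996) and Fakcharoenphol, Rao and Talwar (2003). Our local problems are updated along alternating paths, as in the Permutation algorithm of the two original papers. Exponential perturbations are used to limit movement by Kalai and Vempala (2005), and to form clusters by Miller, Peng and Xu (2013). Multiscale Lipschitz functions with $1/\sqrt{\log n}$ slope per scale go back to Ajtai, Koml\'os and Tusn\'ady (1984). Lemma~\ref{lem:balance} is a variant of the bound of Gupta and Lewi for trees of bounded degree, with the random priorities of Karp, Vazirani and Vazirani (1990). The reductions in Proposition~\ref{prop:normal} are standard; see Bansal et al.\ (2014).

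\section{Our Model and Notation}

We are given a metric $\ell$ and a multiset $S$ of $n$ servers. Requests $r_1,\dots,r_m$, with $m\le n$, are fixed in advance by an oblivious adversary and revealed in order. Let $\OPT$ be the minimum cost of a matching of all requests to distinct servers. A policy is $f(n)$-competitive if its expected cost is at most $f(n)\cdot\OPT$ on every instance.

A metric has doubling dimension $d$ if every ball is covered by $2^d$ balls of half the radius. We use this only through the \emph{packing bound}: for $\rho\ge\delta$, a $\delta$-separated set of server locations of diameter at most $\rho$ has at most $(4\rho/\delta)^d$ points. A normed space of dimension $d$ has doubling dimension $O(d)$.

\paragraph{Notation.} Constants in $O(\cdot)$ depend only on $d$. Since $n$ is used only as an upper bound, we may assume that it exceeds a constant depending on $d$. For a multiset $N$, we write $N(Q)$ for the number of its elements in the set $Q$, and $\theta(N)=\sum_{x\in N}\theta(x)$ for a function $\theta$. The multiset of all requests is $R$, and $\ell(M)$ is the total length of a matching $M$. A \emph{$\delta$-net} is a maximal $\delta$-separated subset. A partition \emph{cuts} a set that meets two of its clusters. We write $\Exp_T$ for the law with density proportional to $e^{-x}$ on $[0,T]$.

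\section{The Tilt-and-Balance (TB) Policy}

\subsection{Preliminaries}

Call an instance \emph{normalized} if it has at most $n$ servers, all requests lie in the set $X$ of server locations, and all distances between distinct points of $X$ lie in $[1,4n^2]$.

\begin{proposition}\label{prop:normal}
Suppose that a policy has expected cost at most $f(n)(\OPT+1)$ on normalized instances, where $f\ge1$. Then there is an $O(f(n))$-competitive policy for all instances. The reduction only rescales the metric and passes to subsets of the server locations.
\end{proposition}

From now on the instance is normalized. The next lemma is used three times to bound the probability of a move.

\begin{lemma}\label{lem:parts}
Let $\xi\sim\Exp_T$ with $1\le T\le\infty$. Let $f$ be non-negative, non-decreasing and piecewise linear with finitely many pieces, with jumps allowed. Then
\[
\E f'(\xi)\le \E f(\xi)+2e^{-T}f(T^-),
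\]
where the last term is absent if $T=\infty$.
\end{lemma}

\subsection{High Level Idea}

Consider a random quadtree. Matching inside it costs, up to a constant, the sum over all cells of the diameter of the cell times its excess of requests over servers. Most of this excess is an artifact. It comes from short optimal edges that happen to cross the boundary of the cell, and it contributes about $\OPT$ at each of the $\log n$ scales.

We remove most of the excess by carrying requests across the boundary in advance. The net number to carry is estimated by much smaller clusters that straddle the boundary. Each of them solves a local matching problem in which a request may be left unserved at a virtual underage cost. A cluster straddles so large a boundary only rarely, so we can afford to follow its solution even though that solution is expensive to maintain.

The estimate can be wrong. If requests and servers alternate along a line, matching everybody to the left costs as much as matching everybody to the right, and clusters of different levels may choose differently. We therefore tilt all distances by one common random function. Suppose that raising the underage cost increases the tilted optimum by a fraction $\mu$ of $\OPT$. We show that, on average, the solution then moves by only about $\sqrt{\mu}\cdot\OPT$. The fractions $\mu$ of disjoint ranges of scales sum to $O(1)$, and this is the source of the square root in our bounds.

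\subsection{Well-Separated Hierarchical Partitions}

Let $\gamma\ge2$ be a constant, fixed below, and set
\[
\Delta_k=\tfrac12\gamma^k\quad(k\in\mathbb Z),\qquad L=\lceil\log_\gamma(8n^2)\rceil,\qquad w=\lceil\log_\gamma L^4\rceil .
\]
Thus $L=\Theta(\log n)$ and $w=\Theta(\log\log n)$.

\begin{lemma}\label{lem:partition}
There are independent random partitions $\cB_0,\dots,\cB_{L-1}$ of $X$ with the following properties. Let $\cP_j$ be the common refinement of $\cB_j,\dots,\cB_{L-1}$, and let $\cP_j=\{X\}$ for $j\ge L$.
\begin{itemize}
\item Clusters of $\cP_j$ have diameter at most $\Delta_j$. In particular, $\cP_0$ consists of singletons.
\item A fixed set of diameter $\delta$ is cut by $\cP_j$ with probability $O(\delta/\Delta_j)$.
\item A cluster of $\cP_{j+1}$ contains at most $\Lambda=(C\gamma)^{d}$ clusters of $\cP_j$, its \emph{children}. Here $C$ is an absolute constant and $d$ is the doubling dimension.
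\end{itemize}
\end{lemma}

We fix $\gamma$ so that $\gamma\ge2(2+\ln\Lambda)$, and we draw two independent hierarchies $(\cP_j)$ and $(\cA_k)$ from Lemma~\ref{lem:partition}. For $k<0$, let $\cA_k$ consist of singletons. Clusters of different levels are regarded as different, even if they are equal as sets.

We make $(\cA_k)$ well separated by stretching distances slightly. For $x\ne y$, let $\kappa(x,y)$ be the largest $k$ for which $\cA_k$ cuts $\{x,y\}$. Set
\[
\ell'(x,y)=\ell(x,y)+\Delta_{\kappa(x,y)}/L,\qquad \ell'(x,x)=0 .
\]
Distinct clusters of $\cA_k$ are then at $\ell'$-distance more than $\Delta_k/L$. Moreover,
\[
\E\,\ell'(x,y)\le\ell(x,y)+\frac1L\sum_{k=0}^{L-1}\Delta_k\cdot O\big(\ell(x,y)/\Delta_k\big)=O(\ell(x,y)).
\]
In the terminology of Foussoul and Goyal, each level is a single well-separated family, with ratio $O(L)$ between diameter and margin.

\subsection{The Local Problems}

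A \emph{tilt} is a random function $\theta_1:X\to\R$, independent of everything else, that is always $\frac14$-Lipschitz with respect to $\ell$. We choose it in Section~\ref{sec:tilts}. We add to it a much smaller term, whose only role is to make the local solutions move slowly. Let $T=\ln n$. Draw independent $\xi_A\sim\Exp_T$ for all clusters $A$ of $\cA_0,\dots,\cA_{L-1}$, and put
\[
\theta_2(x)=-\sum_{i=0}^{L-1}\tau_i\,\xi_{A_i(x)},\qquad \tau_i=\frac{\Delta_i}{8LT},\qquad\theta=\theta_1+\theta_2,
\]
where $A_i(x)$ is the cluster of $\cA_i$ containing $x$. For $x\neq y$ we have $|\theta_2(x)-\theta_2(y)|\le\Delta_{\kappa(x,y)}/(4L)$. Hence $|\theta(x)-\theta(y)|\le\ell'(x,y)/4$.

The \emph{tilted cost} of assigning request $r_t$ to server $s$ is
\[
c(t,s)=\ell'(r_t,s)+\theta(s)-\theta(r_t)+\zeta_{t,s},
\]
where the $\zeta_{t,s}$ are independent and uniform in $[0,1/n]$. They make all the optima below unique, almost surely. We always have
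\begin{equation}\label{eq:cost}
\tfrac12\ell'(r_t,s)\le c(t,s)\le2\ell'(r_t,s)+1/n .
\end{equation}

The \emph{virtual underage cost} of level $k$ is
\[
b_k=\Delta_k/(2L).
\]
The \emph{level-$k$ problem at time $t$} asks for a partial matching of $r_1,\dots,r_t$ to $S$ that minimizes its tilted cost plus $b_k$ times the number of unmatched requests. Let $M_{k,t}$ be its solution and $W_{k,t}$ its value. An edge between two clusters of $\cA_k$ costs more than $b_k$. The problem therefore splits into independent problems, one for each cluster of $\cA_k$.

For a partial matching $M$, let $N(M)$ be the multiset consisting of the locations of its matched servers and its unmatched requests. Write $N_{k,t}=N(M_{k,t})$. We drop the index $t$ when $t=m$.

\begin{lemma}\label{lem:path}
For every $k$ and $t$, the multiset $N_{k,t}$ is obtained from $N_{k,t-1}$ by adding one point $e_{k,t}$. This point lies in the same cluster of $\cA_k$ as $r_t$.
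\end{lemma}

\subsection{The Policy}

Call a cluster of $\cA_k$ \emph{split} if it is cut by $\cP_{k+w}$. Only clusters of levels $1\le k<L-w$ can be split. Before the first request, every cluster of $\cP_0,\dots,\cP_{L-1}$ draws an independent \emph{priority} from $\Exp_\infty$. When $r_t$ arrives, the policy performs two steps.
\begin{enumerate}
\item {\bf Relocate.} If $r_t$ lies in no split cluster, set $\tilde r_t=r_t$. Otherwise, let $k$ be the highest level of a split cluster containing $r_t$, and set $\tilde r_t=e_{k,t}$.
\item {\bf Balance.} Find the lowest cluster of $(\cP_j)$ that contains $\tilde r_t$ and an unused server. Descend from it, always to the child of highest priority that contains an unused server. Assign $r_t$ to an unused server at the singleton reached.
\end{enumerate}

The cost of the policy is governed by the disagreement between levels at the final time. For $k\le k'$, let $D(k,k')$ be the minimum total $\ell$-length of a bijection between $N_k$ and $N_{k'}$ in which every pair lies in one cluster of $\cA_{k'}$. Fix an optimal offline matching $r_t\mapsto s_t^*$, and define
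\[
Z(A)=\sum_{t:\,r_t\in A}\big(2\ell'(r_t,s_t^*)+1/n\big),\qquad Z=Z(X).
\]
These quantities depend only on $(\cA_k)$, and $\E Z=O(\OPT+1)$. We say that a tilt is \emph{$\Phi$-stable} if, on every normalized instance and conditionally on every realization of $(\cA_k)$,
\[
\sum_{k=-w}^{L-w-1}\E\,D(k,k+h)\le\Phi Z\qquad\text{for all }1\le h\le2w .
\]

\begin{lemma}\label{lem:main}
With a $\Phi$-stable tilt, the (TB) policy has expected cost $O(\Phi+1)\cdot(\OPT+1)$.
\end{lemma}

\begin{lemma}\label{lem:linear}
If $X\subset\R^d$ and $\ell$ is the $\ell_1$ distance, there is an $O(\sqrt{Lw})$-stable tilt.
\end{lemma}

\begin{lemma}\label{lem:doubling}
If $X$ has doubling dimension $d$, there is an $O(\sqrt{L}\,w^{5/2})$-stable tilt.
\end{lemma}

After a linear change of coordinates, every norm on $\R^d$ is within a factor $d$ of the $\ell_1$ norm. Proposition~\ref{prop:normal} and Lemmas~\ref{lem:main}--\ref{lem:doubling} therefore give our theorems, stated formally as follows.

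\setcounter{theorem}{0}
\begin{theorem}
For every fixed $d$ and every norm on $\R^d$, online metric matching has a randomized $O(\sqrt{\log n\log\log n})$-competitive policy against an oblivious adversary.
\end{theorem}

\begin{theorem}
For every fixed $d$ and every metric of doubling dimension $d$, online metric matching has a randomized $O(\sqrt{\log n}\,(\log\log n)^{5/2})$-competitive policy against an oblivious adversary.
\end{theorem}

Section~\ref{sec:analysis} proves Lemma~\ref{lem:main}, and Section~\ref{sec:tilts} proves Lemmas~\ref{lem:linear} and~\ref{lem:doubling}. Proofs not given in the main text are in the Appendix. In both sections we condition on $(\cA_k)$.

\section{Analysis of the Tilt-and-Balance (TB) Policy}\label{sec:analysis}

We begin with some facts about the local problems. Let $U_k$ be the number of requests that $M_k$ leaves unmatched. For $A\in\cA_{k'}$ and $k\le k'$, let $W_k(A)$, $U_k(A)$ and $D_A(k,k')$ be the parts of $W_k$, $U_k$ and $D(k,k')$ that lie in $A$.

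\begin{lemma}\label{lem:facts}
The following hold for every tilt.
\begin{enumerate}
\item[(i)] The objective value of a partial matching $M$ is $\theta(N(M))-\theta(R)$ plus a term that does not depend on $\theta$. Switching $M$ along a path component of $M\triangle M'$ moves one element of $N(M)$ from one end of the path to the other. Switching along a cycle does not change $N(M)$.
\item[(ii)] For $k\le k'$ and $A\in\cA_{k'}$, we have $0\le W_k(A)\le W_{k'}(A)\le Z(A)$ and $D_A(k,k')\le4Z(A)$. Moreover, $\ell(M_k)\le2Z$.
\item[(iii)] $\sum_k b_kU_k\le2Z$.
\end{enumerate}
\end{lemma}

By the triangle inequality, the cost of the policy is at most the relocation cost $\sum_t\ell(r_t,\tilde r_t)$ plus the balancing cost, which is the total distance from the points $\tilde r_t$ to their servers.

\vspace{3mm}{\noindent\bf The relocation cost.} A crude bound on the movement of the local solutions is enough.

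\begin{lemma}\label{lem:move}
For every $k$, we have $\E\sum_t\ell(r_t,e_{k,t})=O(L^3Z)$.
\end{lemma}

A cluster of $\cA_k$ has diameter at most $\Delta_k$. It is therefore split with probability $O(\gamma^{-w})=O(L^{-4})$, independently of the points $e_{k,t}$. Summing over fewer than $L$ levels gives
\begin{equation}\label{eq:reloc}
\E\sum_t\ell(r_t,\tilde r_t)=O(Z).
\end{equation}

\vspace{1mm}{\noindent\bf The balancing cost.} Let $\tilde R$ be the multiset of relocated requests. Define the \emph{excess} of level $j$ as
\[
F_j=\sum_{Q\in\cP_j}\big(\tilde R(Q)-S(Q)\big)^+ .
\]

\begin{lemma}\label{lem:balance}
Conditionally on $(\cP_j)$ and on the relocated sequence, the expected balancing cost is $O\big(\sum_{j=0}^{L-1}\Delta_jF_j\big)$.
\end{lemma}

The next lemma explains the definition of a split cluster.

\begin{lemma}\label{lem:excess}
Let $0\le j<L$ and $k=j-w$. Then
\[
\Delta_j\,\E F_j=O(1)\cdot\E\Big[b_{k+2w}U_{k+2w}+D(k,k+2w)+\sum_{i=k+1}^{L}(\gamma^{-w}+\gamma^{k-i})D(k,i)\Big].
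\]
\end{lemma}

\begin{proof}
Call a split cluster \emph{maximal} if it lies in no split cluster of higher level. Maximal clusters are disjoint. By Lemma~\ref{lem:path}, relocation keeps each request inside its maximal cluster, and $\tilde R$ coincides with $N_i$ on a maximal cluster of level $i$. We claim that for every $Q\in\cP_j$,
\begin{equation}\label{eq:decomp}
\tilde R(Q)=N_k(Q)+\sum_{i>k}\ \sum_{A\in\cA_i\text{ maximal}}\big(N_i(A\cap Q)-N_k(A\cap Q)\big).
\end{equation}
Indeed, the complement of the clusters in this sum is a union of clusters $A'\in\cA_k$. If $A'$ is split, it is maximal, and $\tilde R$ coincides with $N_k$ on it. Otherwise, $A'$ lies inside one cluster of $\cP_{k+w}=\cP_j$, and $\tilde R(A')=R(A')=N_k(A')$. This proves \eqref{eq:decomp}.

For each $i>k$, fix a bijection $\Pi_i$ attaining $D(k,i)$. It does not depend on $(\cP_j)$. The multiset $N_{k+2w}$ consists of distinct servers and $U_{k+2w}$ further points. Hence \eqref{eq:decomp} gives
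\begin{align*}
F_j\le U_{k+2w}&+\#\{\text{pairs of }\Pi_{k+2w}\text{ cut by }\cP_j\}\\
&+\sum_{i>k}\#\{\text{pairs of }\Pi_i\text{ cut by }\cP_j\text{ whose cluster in }\cA_i\text{ is split}\}.
\end{align*}
For the first term, $\gamma^w\ge2L$ gives $\Delta_j\le b_{j+w}=b_{k+2w}$. The second term has expectation $O(\E D(k,k+2w)/\Delta_j)$ by Lemma~\ref{lem:partition}.

For the third term, consider a pair of length $\delta$ in a cluster $A\in\cA_i$, where $i+w<L$. If the pair is counted, then either it is cut by $\cP_{i+w}$, or it is cut by one of $\cB_j,\dots,\cB_{i+w-1}$ while $A$ is cut by $\cP_{i+w}$. The last two events are independent. The pair is therefore counted with probability
\[
O\Big(\frac{\delta}{\Delta_{i+w}}+\frac{\delta}{\Delta_j}\gamma^{-w}\Big)=O\Big(\frac{\delta}{\Delta_j}\big(\gamma^{k-i}+\gamma^{-w}\big)\Big).\qedhere
\]
\end{proof}

We now sum Lemma~\ref{lem:excess} over $j$.
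\begin{itemize}
\item The terms $b_{k+2w}U_{k+2w}$ total $O(Z)$ by Lemma~\ref{lem:facts}(iii).
\item The terms $D(k,k+2w)$, and the terms $\gamma^{k-i}D(k,i)$ with $i\le k+2w$, total $O(\Phi Z)$ by stability.
\item There are $O(L^2)$ remaining terms. Each has a coefficient of at most $\gamma^{-w}\le L^{-4}$, and $D(k,i)\le4Z$. They total $O(Z)$.
\end{itemize}
By Lemma~\ref{lem:balance} and \eqref{eq:reloc}, the expected cost is $O((\Phi+1)Z)$. Averaging over $(\cA_k)$ proves Lemma~\ref{lem:main}.

\section{Analysis of the Tilts}\label{sec:tilts}

Fix $k$ and $k'=k+h$, with $1\le h\le2w$. Both proofs bound $D(k,k')$ in terms of $W_{k'}-W_k$. They then use the following consequence of Lemma~\ref{lem:facts}(ii), obtained by telescoping:
\begin{equation}\label{eq:tele}
\sum_{k=-w}^{L-w-1}(W_{k+h}-W_k)\le hZ\le2wZ .
\end{equation}

\subsection{The Linear Tilt: Proof of Lemma~\ref{lem:linear}}

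Let $\theta_1(x)=\langle a,x\rangle$, with $a$ uniform in $[-\frac18,\frac18]^d$. Condition on $\theta_2$ and $\zeta$, and regard the level-$k$ value as a function $W_k(a)$. On the larger cube $[-\frac14,\frac14]^d$, the function $\theta_1$ is still $\frac14$-Lipschitz. The derivative of $W_k$ in $a_i$ is the $i$-th coordinate of
\[
z=\sum_{(r,s)\in M_k}(s-r).
\]
By Lemma~\ref{lem:facts}(ii), $W_k$ is therefore $2Z$-Lipschitz in each coordinate on the larger cube.

Consider the path components $P$ of $M_k\triangle M_{k'}$. Each lies in a cluster of $\cA_{k'}$. Switching $M_k$ along $P$ moves an element of $N_k$ from a point $x_P$ to a point $y_P$, and increases the level-$k$ objective by some $g_P\ge0$. Switching along a cycle cannot decrease the objective either. Switching along all components gives $M_{k'}$, whose level-$k$ objective is at most $W_{k'}$. Hence
\begin{equation}\label{eq:paths}
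D(k,k')\le\sum_P\|y_P-x_P\|_1,\qquad\sum_Pg_P\le W_{k'}-W_k .
\end{equation}

Let $0<\epsilon\le\frac18$, and let $\mathbf e_i$ be a coordinate vector. Under the tilt $a\pm\epsilon\mathbf e_i$, start from $M_k$ and switch along exactly those paths that have become profitable. This shows that
\[
W_k(a\pm\epsilon\mathbf e_i)\le W_k(a)\pm\epsilon z_i-\sum_P\big(\mp\epsilon(y_P-x_P)_i-g_P\big)^+ .
\]
Adding the two inequalities and using \eqref{eq:paths}, we get
\begin{equation}\label{eq:second}
\epsilon\sum_P|(y_P-x_P)_i|\le(W_{k'}-W_k)+\big[2W_k(a)-W_k(a+\epsilon\mathbf e_i)-W_k(a-\epsilon\mathbf e_i)\big].
\end{equation}

The bracket is small on average. Write $\omega(t)$ for $W_k$ as a function of $a_i=t$, and let $\eta=\frac18$. Then
\begin{align*}
&\int_{-\eta}^{\eta}\big[2\omega(t)-\omega(t+\epsilon)-\omega(t-\epsilon)\big]dt\\
&\qquad=\int_{\eta-\epsilon}^{\eta}[\omega(t)-\omega(t+\epsilon)]dt+\int_{-\eta}^{-\eta+\epsilon}[\omega(t)-\omega(t-\epsilon)]dt\le4\epsilon^2Z .
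\end{align*}
Since $a_i$ has density $4$, the bracket has expectation at most $16\epsilon^2Z$. Summing \eqref{eq:second} over $i$ gives
\[
\E D(k,k')\le d\Big(\frac{\E[W_{k'}-W_k]}{\epsilon}+16\epsilon Z\Big).
\]
Take $\epsilon=\sqrt{w/L}$, which is at most $\frac18$ for large $n$, and sum over the $L$ values of $k$. By \eqref{eq:tele}, the total is at most $18d\sqrt{Lw}\,Z$. \qed

\subsection{The Multiscale Tilt: Proof of Lemma~\ref{lem:doubling}}

For $0\le i<L$, let $V_i$ be a $\Delta_i/8$-net of $X$. For $v\in V_i$, define the bump
\[
\varphi_{i,v}(x)=\min\big\{1,\ (2-4\ell(x,v)/\Delta_i)^+\big\}.
\]
It equals $1$ within distance $\Delta_i/4$ of $v$, and vanishes beyond distance $\Delta_i/2$. Let $T_0=C_1\ln L$ and $\sigma=1/(C_2\sqrt{L\ln L})$, where $C_1$ and $C_2$ are large constants depending on $d$. Draw independent $\xi_{i,v}\sim\Exp_{T_0}$, and put
\[
\psi(x)=-\sigma\sum_{i,v}\Delta_i\,(\xi_{i,v}-\E\xi_{i,v})\,\varphi_{i,v}(x),\qquad
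\theta_1(x)=\min_{y\in X}\Big(\psi(y)+\tfrac14\ell(x,y)\Big).
\]
The function $\theta_1$ is always $\frac14$-Lipschitz.

Fix $A\in\cA_{k'}$ and let $\delta=\Delta_{k-w}$. Let $G$ be the event that $|\psi(x)-\psi(y)|\le\ell(x,y)/8$ for all $x\in A$ and $y\in X$ with $\ell(x,y)\ge\delta/8$. The slopes of the $L$ scales add up like a random walk, which gives the following lemma.

\begin{lemma}\label{lem:good}
If $C_2$ is large enough, then $\Prob(G)\ge1-1/L$.
\end{lemma}

\vspace{1mm}{\noindent\bf Thresholds.} Consider only the requests and servers in $A$. By the standard theory of successive shortest paths, the minimum-cost matchings of consecutive sizes differ by one augmenting path, and the costs of these paths are non-decreasing. If the request $r$ starts one of these paths, let $\lambda_r$ be the tilted cost of the path and $y_r$ the server at its other end. Otherwise, let $\lambda_r=\infty$. Under an underage cost $\lambda$ different from all thresholds, $r$ is unmatched exactly when $\lambda<\lambda_r$.

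Call $r$ \emph{active} if $b_k<\lambda_r<b_{k'}$. There are at most $U_k(A)$ active requests, and
\[
D_A(k,k')\le\sum_{r\text{ active}}\ell(r,y_r).
\]
Let $f_r=(\min\{\lambda_r,b_{k'}\}-b_k)^+$. The derivative of the optimal value in $\lambda$ is the number of unmatched requests, so
\begin{equation}\label{eq:fsum}
\sum_rf_r=W_{k'}(A)-W_k(A)\le Z(A).
\end{equation}

\vspace{1mm}{\noindent\bf Long paths are rare.} Fix a scale $i$ with $\max\{k-w,0\}\le i<\min\{k',L\}$, and a request $r$ in $A$. Fix $v=v(r)\in V_i$ within distance $\Delta_i/8$ of $r$. Condition on all random variables except $\xi=\xi_{i,v}$, and suppose that $G$ holds for some value of $\xi$.

Changing $\xi$ changes each slope of $\psi$ by at most $4\sigma T_0$, which is less than $\frac18$ for large $n$. So for \emph{every} value of $\xi$ and every $x\in A$, the minimum defining $\theta_1(x)$ is attained only within distance $\delta/8\le\Delta_i/8$ of $x$. Consequently, for $x\in A$ and away from finitely many values of $\xi$,
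\begin{equation}\label{eq:push}
-\sigma\Delta_i\le\frac{\partial\theta(x)}{\partial\xi}\le0,\qquad
\frac{\partial\theta(r)}{\partial\xi}=-\sigma\Delta_i,\qquad
\frac{\partial\theta(x)}{\partial\xi}=0\ \text{ if }\ell(r,x)>\Delta_i .
\end{equation}

Because of the perturbation $\zeta$, the function $f_r(\xi)$ is almost surely well defined outside a finite set, and piecewise linear with finitely many pieces. We claim that it is non-decreasing. Suppose not. Then for some $\lambda$ and some $\xi'<\xi''$, the request $r$ is unmatched in the unique optimum $M'$ at $\xi'$ and matched in the unique optimum $M''$ at $\xi''$. Switching $M'$ along the path of $M'\triangle M''$ that starts at $r$ moves an element of $N(M')$ from $r$ to some point $y$. At $\xi'$, this switch strictly increases the objective. By \eqref{eq:push}, $\theta(y)-\theta(r)$ is non-decreasing in $\xi$, so the switch also strictly increases the objective at $\xi''$. Undoing it in $M''$ then improves $M''$, a contradiction.

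On each piece where $r$ is active, $\lambda_r$ equals $\theta(y_r)-\theta(r)$ plus a constant. By \eqref{eq:push},
\[
f_r'(\xi)\ge\sigma\Delta_i\cdot\one\{r\text{ active and }\ell(r,y_r)>\Delta_i\}.
\]
Apply Lemma~\ref{lem:parts}, remove the conditioning, and sum over $r$. By \eqref{eq:fsum}, the boundary terms of all requests with the same $v(r)$ total at most $2e^{-T_0}Z(A)$. The number of distinct points $v(r)$ is $L^{O(1)}$ by the packing bound, because $\Delta_{k'}/\Delta_i\le\gamma^{3w}=O(L^{12})$. For $C_1$ large enough, we obtain
\begin{equation}\label{eq:count}
\sigma\Delta_i\;\E\Big[\one_G\cdot\#\{r\text{ active}:\ell(r,y_r)>\Delta_i\}\Big]\le\E\big[W_{k'}(A)-W_k(A)\big]+Z(A)/L .
\end{equation}

\vspace{1mm}{\noindent\bf Conclusion.} Non-zero distances exceed $\Delta_0$, and $A$ has diameter at most $\Delta_{\min\{k',L\}}$. Hence
\[
\ell(r,y_r)\le\delta+\sum_i\Delta_{i+1}\one\{\ell(r,y_r)>\Delta_i\},
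\]
where $i$ ranges over the at most $3w$ scales considered above. Also $\delta\le b_k$. We use \eqref{eq:count} on $G$, and the bound $D_A\le4Z(A)$ on its complement. This gives
\[
\E D_A(k,k')\le b_k\E U_k(A)+\frac{3\gamma w}{\sigma}\Big(\E[W_{k'}(A)-W_k(A)]+\frac{Z(A)}{L}\Big)+\frac{4Z(A)}{L}.
\]
Sum over $A$ and over the $L$ values of $k$. By Lemma~\ref{lem:facts}(iii) and \eqref{eq:tele}, the total is $O(w^2Z/\sigma)=O(\sqrt L\,w^{5/2}Z)$. \qed

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Ajtai, M., J. Koml\'os and G. Tusn\'ady (1984). On optimal matchings. \emph{Combinatorica}.

Bansal, N., N. Buchbinder, A. Gupta and J. Naor (2014). A randomized $O(\log^2k)$-competitive algorithm for metric bipartite matching. \emph{Algorithmica}.

Bartal, Y. (1996). Probabilistic approximation of metric spaces and its algorithmic applications. \emph{FOCS}.

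Fakcharoenphol, J., P. Manurangsi and P. Vajanopath (2026). $O(1)$-competitive stochastic online metric matching in general metrics. arXiv:2611.39159.

Fakcharoenphol, J., S. Rao and K. Talwar (2003). A tight bound on approximating arbitrary metrics by tree metrics. \emph{STOC}.

Fan, C. and M. Kang (2026). Constant competitive ratios for stochastic online metric matching. arXiv:2611.40856.

Foussoul, A. and V. Goyal (2024). Distributionally robust newsvendor on a metric. arXiv:2410.12134.

Gor, P., S. Roy and K. Varadarajan (2026). Near-optimal online metric matching on $\Delta$-ary HSTs. arXiv:2609.25292.

Gupta, A. and K. Lewi (2012). The online metric matching problem for doubling metrics. \emph{ICALP}.

Kalai, A. and S. Vempala (2005). Efficient algorithms for online decision problems. \emph{J. Comput. Syst. Sci.}

Kalyanasundaram, B. and K. Pruhs (1993). Online weighted matching. \emph{J. Algorithms}.

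Karp, R., U. Vazirani and V. Vazirani (1990). An optimal algorithm for on-line bipartite matching. \emph{STOC}.

Khuller, S., S. Mitchell and V. Vazirani (1994). On-line algorithms for weighted bipartite matching and stable marriages. \emph{Theor. Comput. Sci.}

Meyerson, A., A. Nanavati and L. Poplawski (2006). Randomized online algorithms for minimum metric bipartite matching. \emph{SODA}.

Miller, G., R. Peng and S. C. Xu (2013). Parallel graph decompositions using random shifts. \emph{SPAA}.

Nayyar, K. and S. Raghvendra (2017). An input sensitive online algorithm for the metric bipartite matching problem. \emph{FOCS}.

Optimal deterministic online matching and transportation in doubling spaces. Preprint, arXiv:2612.32911.

Optimal online metric matching on the line. Preprint, arXiv:2612.47451.

Peserico, E. and M. Scquizzato (2023). Matching on the line admits no $o(\sqrt{\log n})$-competitive algorithm. \emph{ACM Trans. Algorithms}.

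Raghvendra, S. (2018). Optimal analysis of an online algorithm for the bipartite matching problem on a line. \emph{SoCG}.

Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.
\par\endgroup

\newpage
\appendix
{\noindent\Huge Appendix}

\section{The Tilt-and-Balance (TB) Policy: Omitted Proofs}

\subsection{Proof of Proposition~\ref{prop:normal}}

{\noindent\bf A known bound on the optimum.} Fix $\Gamma>0$, and consider a sequence whose optimum is at most $\Gamma$. Take a $\Gamma/n$-net of the server locations, and move every server and request to its nearest net point. The servers move by at most $\Gamma$ in total, and the requests by at most $2\Gamma$. So the cost of any matching changes by at most $3\Gamma$, and the new optimum is at most $4\Gamma$.

Multiply distances by $n/\Gamma$, and join two net points if their distance is at most $4n$. Each connected component has diameter at most $4n^2$, and no optimal edge leaves a component. The components are thus at most $n$ normalized instances, whose optima total at most $4n$. Running the given policy on each of them costs at most $5nf(n)$ in expectation. In the original units, this defines a policy $\mathsf{ALG}_\Gamma$ of expected cost $O(f(n)\Gamma)$.

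\vspace{2mm}{\noindent\bf Removing the bound.} Let $\OPT_t$ be the optimum of the first $t$ requests. While $\OPT_t=0$, match at distance zero, and let $Y_t$ be the set of servers used. Afterwards, let $\Gamma_t$ be the least power of two that is at least $\OPT_t$. Let $Y_t$ be the set of servers used by a simulation of $\mathsf{ALG}_{\Gamma_t}$ on $r_1,\dots,r_t$, with one fixed random seed for each value of $\Gamma$.

Write $\mathcal W$ for the minimum cost of a bijection between two multisets. It satisfies the triangle inequality, and it depends only on the difference of the two multisets. Let $c_t=\mathcal W(Y_{t-1}+r_t,Y_t)$. If $\Gamma_t=\Gamma_{t-1}$, then $c_t$ is at most the simulated cost of step $t$. Otherwise, it is at most the sum of the total costs of the old and new simulations. The values of $\Gamma$ that occur sum to at most $4\OPT$, so $\E\sum_tc_t=O(f(n)\OPT)$.

Finally, let $V_t$ be the set of servers actually used, and let $\Psi_t=\mathcal W(S\setminus V_t,S\setminus Y_t)$. There is a bijection between $S\setminus V_{t-1}$ and $(S\setminus Y_t)+r_t$ of cost at most $\Psi_{t-1}+c_t$. Assign $r_t$ to its partner under this bijection. The cost of the step plus $\Psi_t$ is then at most $\Psi_{t-1}+c_t$. Since $\Psi_0=0$, the total cost is at most $\sum_tc_t$. \qed

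\subsection{Proof of Lemma~\ref{lem:parts}}

Jumps only add mass to the measure $df$. Integrating by parts,
\[
\int_0^Te^{-x}f'(x)\,dx\le\int_{(0,T)}e^{-x}\,df(x)=e^{-T}f(T^-)-f(0^+)+\int_0^Te^{-x}f(x)\,dx .
\]
Drop the term $-f(0^+)$ and divide by $1-e^{-T}\ge\frac12$. \qed

\subsection{Proof of Lemma~\ref{lem:partition}}

To build $\cB_j$, take an ordered $\Delta_j/4$-net and a radius $\varrho$ uniform in $[\Delta_j/4,\Delta_j/2]$. Assign each point to the first net point within distance $\varrho$. The clusters have diameter at most $\Delta_j$. For $j\ge L$, the set $X$ itself has diameter at most $4n^2\le\Delta_j$.

A set of diameter $\delta\le\Delta_j$ is cut by $\cB_j$ only if one of the balls contains some but not all of it. By the packing bound, there are $O(1)$ candidate centers. For each of them, $\varrho$ must fall in an interval of length at most $\delta$. The probability is therefore $O(\delta/\Delta_j)$, and this is trivial when $\delta>\Delta_j$. A geometric sum gives the same bound for $\cP_j$.

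The children of a cluster of $\cP_{j+1}$ correspond to distinct net points within distance $\Delta_j/2$ of it. The packing bound gives the last claim. \qed

\subsection{Proof of Lemma~\ref{lem:path}}

Suppose that $M_{k,t-1}\triangle M_{k,t}$ has a component that avoids $r_t$. We can switch either matching along it, and the two objectives change by opposite amounts. This contradicts the unique optimality of both matchings.

So the difference is empty, or is one path starting at $r_t$. If it is empty, then $r_t$ is unmatched and $e_{k,t}=r_t$. Otherwise, the path ends at a newly matched server or at a newly unmatched request, and $e_{k,t}$ is the location of this end. No edge of the path leaves the cluster of $r_t$. \qed

\section{Analysis of the Policy and the Tilts: Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:facts}}

(i) The $\theta$-terms of the edges of $M$ sum to $\theta(\text{matched servers})-\theta(\text{matched requests})$, which is $\theta(N(M))-\theta(R)$. A switch changes the status of only the two ends of a path. Since $|N(M)|=m$ for every $M$, one end leaves $N(M)$ and the other enters it.

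(ii) Costs are non-negative, and raising the underage cost cannot decrease the optimum. To bound $W_{k'}(A)$, use the edges $(r_t,s_t^*)$ that lie in $A$, and leave the other requests of $A$ unmatched. Each of the latter pays $b_{k'}\le\ell'(r_t,s_t^*)$. So $W_{k'}(A)\le Z(A)$ by \eqref{eq:cost}. Again by \eqref{eq:cost}, the edges of $M_k$ in $A$ have total length at most $2Z(A)$, and so do those of $M_{k'}$. Pairing the ends of the paths of $M_k\triangle M_{k'}$ gives $D_A(k,k')\le4Z(A)$.

(iii) Using $M_k$ in the level-$(k-1)$ problem shows that
\[
W_k-W_{k-1}\ge(b_k-b_{k-1})U_k\ge b_kU_k/2 .
\]
The sum telescopes, and $0\le W_k\le Z$ for all $k$. \qed

\subsection{Proof of Lemma~\ref{lem:move}}

Let $u_t=W_{k,t}-W_{k,t-1}$. Deleting a request cannot increase the optimum, so $u_t\ge0$. Also $\sum_tu_t=W_k\le Z$.

Fix $0\le i<L$ and let $A=A_i(r_t)$. Condition on all variables except $\xi_A$. Then $u_t$ is a continuous piecewise linear function of $\xi_A$. By Lemmas~\ref{lem:path} and~\ref{lem:facts}(i), its derivative is almost everywhere
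\[
\frac{\partial\theta(e_{k,t})}{\partial\xi_A}-\frac{\partial\theta(r_t)}{\partial\xi_A}=\tau_i\,\one\{e_{k,t}\notin A\}.
\]
Lemma~\ref{lem:parts} gives $\tau_i\,\Prob(e_{k,t}\notin A)\le\E u_t+2Z/n$. Summing over $t$,
\[
\sum_t\Prob\big(e_{k,t}\notin A_i(r_t)\big)\le3Z/\tau_i .
\]
Finally, $\ell(r_t,e_{k,t})\le\sum_{i=0}^{L-1}\Delta_{i+1}\one\{e_{k,t}\notin A_i(r_t)\}$, and $\Delta_{i+1}/\tau_i=8\gamma LT=O(L^2)$. \qed

\subsection{Proof of Lemma~\ref{lem:balance}}

In this proof, requests are located at the points $\tilde r_t$. Let $\mathrm{in}(Q)$ be the number of requests from outside $Q$ that are served in $Q$, and let $I_j=\sum_{Q\in\cP_j}\mathrm{in}(Q)$. The balancing cost is at most $\sum_{j<L}\Delta_{j+1}I_j$, and $I_L=0$.

Fix $Q\in\cP_{j+1}$, with children $Q_1,\dots,Q_p$ of priorities $\xi_1,\dots,\xi_p$. The sequence of requests served in $Q$ does not depend on these priorities, and we condition on it. Call a request of this sequence \emph{regular} if it is among the first $S(Q_i)$ requests located in some child $Q_i$. Call the other requests \emph{tokens}. The number $K$ of tokens satisfies
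\[
K\le\mathrm{in}(Q)+\sum_i\big(\tilde R(Q_i)-S(Q_i)\big)^+ .
\]

Give $Q_i$ one slot of value $\xi_i$ for each of its servers. The numbers of unused servers in the children evolve as in the following process.
\begin{itemize}
\item A new token takes the free slot of highest value.
\item A regular request in $Q_i$ deletes a slot of $Q_i$, and deletes a free one if possible.
\item If the deleted slot held a token, this token is \emph{displaced} to the free slot of highest value.
\end{itemize}
So $\sum_i\mathrm{in}(Q_i)$ is at most $K$ plus the number of displacements.

The tokens always occupy the most valuable remaining slots. Their total value is therefore a continuous piecewise linear function of $\xi_i$, whose derivative is the number of tokens in $Q_i$. Let $u_t\ge0$ be the drop in this total value caused by a regular request $t$ in $Q_i$. Then $\partial u_t/\partial\xi_i$ is the indicator that $t$ displaces a token. By Lemma~\ref{lem:parts}, this has probability at most $\E u_t$.

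The total value starts at zero, remains non-negative, and rises by at most $\max_i\xi_i$ for each new token. Hence $\sum_tu_t\le K\max_i\xi_i$. Since $\E\max_i\xi_i\le1+\ln\Lambda$, we obtain
\[
\E I_j\le(2+\ln\Lambda)(\E I_{j+1}+F_j)\le\tfrac\gamma2(\E I_{j+1}+F_j).
\]
Multiplying by $\Delta_j$ and summing over $j$ gives $\sum_j\Delta_j\E I_j\le\gamma\sum_j\Delta_jF_j$. \qed

\subsection{Proof of Lemma~\ref{lem:good}}

Fix $x\ne y$. By the packing bound, $O(1)$ bumps of each scale are non-zero at $x$ or $y$. The slope $(\psi(x)-\psi(y))/\ell(x,y)$ is thus a sum of $q=O(L)$ independent terms $a_l(\xi_l-\E\xi_l)$, with $|a_l|\le4\sigma$. In particular, $\psi$ is always $O(L\sigma T_0)$-Lipschitz, and hence $L$-Lipschitz for large $n$.

The variables $\xi_l$ have sub-exponential norm bounded by an absolute constant. Bernstein's inequality (Vershynin, 2018, Theorem~2.8.2) then states that, for an absolute constant $c>0$,
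\[
\Prob\Big(\Big|\sum_la_l(\xi_l-\E\xi_l)\Big|>t\Big)\le2\exp\Big(-c\min\Big\{\frac{t^2}{q\max_la_l^2},\frac{t}{\max_l|a_l|}\Big\}\Big).
\]
Take $t=\frac1{16}$. For any prescribed constant $K$, this probability is at most $L^{-K}$ once $C_2$ is large enough.

Consider the $O(L)$ values $\rho=2^p\delta/8\le4n^2$, with $p\ge0$ an integer. For each of them, take a $\rho/(100L)$-net of the set of points within distance $2\rho$ of $A$. This set has diameter at most $\Delta_{k'}+4\rho=O(L^{12}\rho)$, so the net has $L^{O(1)}$ points. By a union bound, with probability at least $1-1/L$, every pair of points from the same net has slope at most $\frac1{16}$ in absolute value.

On this event, let $x\in A$ and $y\in X$ satisfy $\rho\le\ell(x,y)<2\rho$. Replacing $x$ and $y$ by their nearest net points gives
\[
|\psi(x)-\psi(y)|\le\frac{\ell(x,y)+\rho/50}{16}+\frac{\rho}{50}\le\frac{\ell(x,y)}8 .
\]
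So $G$ holds. \qed

\end{document}
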